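# Exponential torsion growth in normal towers of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-volume hyperbolic 3-manifold has an exhausting tower of regular finite covers along which the torsion in first homology grows exponentially in the degree. This gives the first finitely presented groups with this property. The same holds for all hyperbolic free-by-cyclic groups, and we show that their $L^2$-torsion is nonzero.

## 1. Introduction

A *residual chain* in a group $\Lambda$ is a nested sequence of finite-index **normal** subgroups $\Lambda_i$ with trivial intersection. We say that $\Lambda$ has *exponential torsion growth* if some residual chain satisfies

$$\liminf_{i\to\infty}\frac{\log|\operatorname{Tor}H_1(\Lambda_i;\mathbb Z)|}{[\Lambda:\Lambda_i]}>0. \tag{1}$$

Let $M$ be a compact, connected, orientable, irreducible 3-manifold with empty or toroidal boundary and infinite fundamental group. Write $\operatorname{vol}(M)$ for the total volume of its hyperbolic pieces. Conjectures of Bergeron–Venkatesh, Lê and Lück [BV, Le2, Lü] predict that the ratio in (1) tends to $\operatorname{vol}(M)/6\pi$ for a suitable residual chain in $\pi_1M$.

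Even positivity was not known for any $M$. Indeed, it was open whether *any* finitely presented group has exponential torsion growth. This question is highlighted by Ascari and Fruchter [AF] and is Question 1 of [Ru].

**Previous results.**

* Lê [Le2] proved that the upper limit is at most $\operatorname{vol}(M)/6\pi$.
* Every finite abelian group is a summand of the first homology of a finite cover of any closed hyperbolic 3-manifold (Sun [Su]). Ascari and Fruchter [AF] proved the analogue for hyperbolic graphs of free groups with cyclic edge groups, apart from the obvious exceptions.
* Liu [Li1] obtained exponential growth for closed hyperbolic 3-manifolds along exhausting towers that are *not normal*. Normality is essential to the problem: books of $I$-bundles can have such towers, yet never satisfy (1) along a residual chain [Fr]. Non-normal exhausting towers can also have no torsion at all [Gu].
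* Exponential growth was also known along abelian towers, which are not exhausting (see [Le1]), with strongly acyclic twisted coefficients [BV], in homological degree two [AOS], and for infinitely presented groups [KKN].

**New results.**

**Theorem A.** *If $\operatorname{vol}(M)>0$, then $\pi_1M$ has exponential torsion growth. So does every group containing $\pi_1M$ with finite index. In particular, every lattice in $\operatorname{Isom}(\mathbb H^3)$ has exponential torsion growth.*

This answers the question above. Combined with Lê's bound, it shows that **$\pi_1M$ has exponential torsion growth if and only if $\operatorname{vol}(M)>0$.** We do not prove that the rate equals $\operatorname{vol}(M)/6\pi$. Our rate is a positive constant depending on the group.

**Theorem B.** *Let $G=F_n\rtimes\mathbb Z$ be hyperbolic, with $n\ge2$. Then $G$ has exponential torsion growth, and its $L^2$-torsion satisfies $-\rho^{(2)}(G)>0$.*

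Clay [Cl] conjectured that $-\rho^{(2)}>0$ whenever the monodromy grows exponentially; see [CF] for recent discussion. Theorem B proves this for all atoroidal monodromies.

**Theorem C.** *Let $\phi$ be an orientation-preserving pseudo-Anosov homeomorphism of a compact orientable surface $\Sigma$. There are $\varepsilon>0$ and an exhausting tower of regular finite covers $\Sigma_i\to\Sigma$, with lifts $\phi_i$ of $\phi$, such that $\phi_i$ has at least $\varepsilon\deg(\Sigma_i\to\Sigma)$ eigenvalues of modulus at least $1+\varepsilon$ on $H_1(\Sigma_i;\mathbb C)$, counted with multiplicity.*

The existence of one eigenvalue off the unit circle in one cover was McMullen's conjecture. It was proved by Liu [Li2] and, for surfaces with boundary, by Hadari [Had].

**Method.** After passing to a fibered cover, torsion in abelian towers is controlled by the Mahler measure of a polynomial that counts closed orbits. We show that a cohomology class in a finite cover isolates a subsystem freely generated by exactly two closed orbits (§4). In suitable normal covers this subsystem contributes the determinant of a matrix with independent random phases. We bound that determinant below using the van der Waerden inequality (§3), and convert the bound into torsion (§5). We do not use the determinant approximation conjecture, which is false in general [Ka].

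Passing to extremal subgraphs of a transition graph is an idea from [Had, Li2]. The covers in §4 come from the reflection construction of Scott and Haglund [Hag], in the "imitator" form of [Sh].

## 2. Labelled graphs and Mahler measure

Let $A$ be a finitely generated free abelian group and $0\ne f\in\mathbb C[A]$. The Mahler measure $m(f)$ is the mean of $\log|f|$ over the unitary characters of $A$. It is additive on products and unchanged by injective homomorphisms $A\to A'$.

Given a homomorphism $\psi:A\to\mathbb Q$, let $f_\psi$ be the sum of the terms of $f$ on which $\psi$ is minimal. Jensen's formula gives

$$m(f)\ge m(f_\psi). \tag{2}$$

In particular $m(f)\ge0$ if $f$ has integer coefficients.

Throughout §§2–4, $\Lambda$ is a finitely generated group, $G\le\Lambda$ is a finite-index subgroup that embeds in a right-angled Artin group, and $\varphi:G\to\mathbb Z$ is a homomorphism. Then $G$ embeds in a finitely generated right-angled Coxeter group [DJ], and $G$ is residually a finite $p$-group for every prime $p$ [DK].

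A *$G$-graph* $\mathcal T$ is a finite directed graph in which each edge has a sign $\epsilon(e)=\pm1$ and a label $\lambda(e)\in G$. Paths are directed, and signs and labels multiply along them. We require $\varphi(\lambda(\gamma))>0$ for every nontrivial closed path $\gamma$. A *rose* $R(g_1,\dots,g_r)$ is a $G$-graph with one vertex, labels $g_1,\dots,g_r$, and arbitrary signs.

For a finite right $G$-set $X$, the $G$-graph $\mathcal T\times X$ has an edge $(v,\xi)\to(v',\xi\lambda(e))$, with the sign and label of $e$, for each edge $e:v\to v'$ and each $\xi\in X$.

Let $K\lhd G$ have finite index. Put $K^{\rm f}=K^{\rm ab}/\text{torsion}$ and $\mathcal T_K=\mathcal T\times(K\backslash G)$. A closed path $\gamma$ at $(v,Kg)$ has a well-defined class $[\gamma]=[g\lambda(\gamma)g^{-1}]\in K^{\rm f}$. Define

$$p_K(\mathcal T)=\sum_{\{\gamma_1,\dots,\gamma_k\}}\prod_i\bigl(-\epsilon(\gamma_i)[\gamma_i]\bigr)\in\mathbb Z[K^{\rm f}],\qquad \mu_K(\mathcal T)=\frac{m(p_K(\mathcal T))}{[G:K]}.$$

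The sum is over all sets of disjoint simple cycles in $\mathcal T_K$. Thus $p_K=\det(I-\mathsf A)$ for a weighted adjacency matrix $\mathsf A$ of $\mathcal T_K$, and its constant term is $1$. We will use three immediate properties.

* The number $\mu_K$ is nonnegative and additive over strongly connected components.
* Subdividing an edge does not change $\mu_K$. Here the first piece keeps the sign and label, and the other pieces get trivial ones.
* Replacing $G$ by a subgroup $G'$ containing $K$ and all labels does not change $\mu_K$. Indeed, $\mathcal T_K$ splits into $[G:G']$ pieces whose polynomials differ by automorphisms of $K^{\rm f}$.

**Theorem 2.1.** *Let $\mathcal T$ be a strongly connected $G$-graph with more than one simple cycle, such that $\varphi(\lambda(e))=1$ for all edges $e$. Assume that:*

1. *distinct closed paths at a base vertex have distinct labels;*
2. *in the group $\Gamma$ generated by these labels, any two nontrivial normal subgroups intersect nontrivially.*

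*Then there are $c>0$ and a residual chain $(K_j)$ of $\Lambda$, contained in $G$, with $\mu_{K_j}(\mathcal T)\ge c$ for all $j$.*

Our tool for simplifying a graph is the following. A *cocycle* is a map $\kappa:X\times G\to\mathbb Q$ with $\kappa(\xi,gg')=\kappa(\xi,g)+\kappa(\xi g,g')$. It assigns the *cost* $\kappa(\xi,\lambda(e))$ to the edge of $\mathcal T\times X$ determined by $e$ and $\xi$.

**Lemma 2.2.** *Suppose all closed paths in $\mathcal T\times X$ have nonnegative cost. Let $x$ be a vertex of a subdivision of $\mathcal T\times X$. Suppose the zero-cost closed paths at $x$ are exactly the concatenations of $\gamma_1,\dots,\gamma_r$, where each $\gamma_i$ visits $x$ only at its ends. Let $R$ be the rose with the signs and labels of the $\gamma_i$. Then*
$$\mu_K(\mathcal T)\ge\mu_K(R)/|X|$$
*for every finite-index $K\lhd G$ acting trivially on $X$.*

*Proof.* Let $\mathcal Z$ be the union of the zero-cost closed paths. Each edge of $\mathcal Z$ has a return path of opposite cost. Concatenating these return paths shows that every closed path in $\mathcal Z$ has cost zero.

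The set $X\times(K\backslash G)$ is the disjoint union of the orbits $\{(\xi g,Kg):g\in G\}$ for $\xi\in X$. Hence $(\mathcal T\times X)_K$ consists of $|X|$ copies of $\mathcal T_K$. In the copy indexed by $\xi$, a closed path of class $[k]$ has cost $\kappa(\xi,k)$, which is a homomorphism in $k\in K$. Applying (2) to each copy gives $|X|\mu_K(\mathcal T)\ge\mu_K(\mathcal Z)$.

Let $\mathcal C$ be the strongly connected component of $x$ in $\mathcal Z$. It has only finitely many first-return loops at $x$, so $\mathcal C\setminus\{x\}$ has no cycle. Taking the Schur complement onto the vertices over $x$ gives $p_K(\mathcal C)=p_K(R)$. ∎

## 3. A lower bound for free roses

Call $R(g_1,\dots,g_r)$ *free* if there are a finite-index subgroup $G'\le G$ containing the $g_i$ and a homomorphism $q:G'\to F_r$ taking $(g_1,\dots,g_r)$ to a basis.

**Proposition 3.1.** *Let $R$ be a free rose with two petals, and let $G_0\le G$ have finite index. There is a residual chain $(K_j)$ of $\Lambda$, contained in $G_0$, with $\inf_j\mu_{K_j}(R)>0$.*

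Write $\|f\|$ for the $\ell^2$ norm of the coefficients of $f$. Bounds of the following kind for a single linear form are known [RTV].

**Lemma 3.2.** *If $f\neq0$ is homogeneous linear in each of $n$ disjoint sets of variables, and involves no other variables, then $m(f)\ge\log\|f\|-8n\log2$.*

*Proof.* First let $f=\sum_{i\le r}c_iz_i$ with $\|f\|=1$. Let $D$ be the supremum of $-m(f)$ over all such forms in $r$ variables. By (2), $m(f)\ge\log\max|c_i|$, so $0\le D<\infty$.

If some $|c_i|\ge\frac12$, then $-m(f)\le\log2$. Otherwise write $f=f_1+f_2$ in disjoint variables, with $\|f_i\|\ge\frac12$. Rotating the variables of $f_2$ and applying Jensen's formula gives $m(f)=\mathbb E\log\max(|f_1|,|f_2|)$. Since $\mathbb E|f_2|^4\le2\|f_2\|^4$, the Paley–Zygmund inequality gives $u:=\mathbb P(|f_2|\ge\frac14)\ge\frac14$. By independence,
$$-m(f)\le u\log4+(1-u)(\log2+D)\le\log4+\tfrac34D.$$
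Therefore $D\le8\log2$.

In general write $f=\sum_\nu f_\nu\,\nu$, where the $f_\nu$ are nonzero linear forms in the first set of variables and the $\nu$ are distinct monomials in the others. Put $u_\nu=\|f_\nu\|^2/\|f\|^2$. By induction, concavity of the logarithm, and the linear case,
$$m(f)+8(n-1)\log2\ \ge\ \tfrac12\mathbb E\log\sum_\nu|f_\nu|^2\ \ge\ \sum_\nu u_\nu\, m\bigl(f_\nu/\sqrt{u_\nu}\bigr)\ \ge\ \log\|f\|-8\log2 .\qquad∎$$

*Proof of Proposition 3.1.* We use the following move on a free rose $R$ with homomorphism $q:G'\to F_s$. Let $\Omega$ be a finite $F_s$-set, and let $\Theta$ be a strongly connected subgraph of its directed Schreier graph. Suppose the first-return loops of $\Theta$ at a vertex $o$ form a finite basis of $\pi_1(\Theta,o)$. Substituting the petals of $R$ into these positive words gives a rose $R'$.

The rose $R'$ is free with respect to $q^{-1}(\operatorname{Stab}o)$, because $\pi_1(\Theta,o)$ is a free factor of $\operatorname{Stab}o$. Give the edges of $\Theta$ cost $0$ and all other edges cost $1$. Since $F_s$ is free, this defines a cocycle. Lemma 2.2, applied in $G'$, gives
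$$\mu_K(R)\ge\mu_K(R')/|\Omega|\quad\text{whenever }K\le G'\text{ acts trivially on }\Omega. \tag{3}$$

*Step 1: many petals.* Put $r=2^{20}$, and let $x,y$ be the basis of $F_2$. Form $\Theta$ from an $x$-path $o\to o_1\to\dots\to o_{r+3}$, a $y$-path $o'_{r+3}\to\dots\to o'_1\to o$, and a two-edge path labelled $yx$ from each $o_i$ to $o'_i$. The letters act by partial injections on the vertices, and we extend these to permutations. The first-return loops are $x^iyxy^i$, and they form a basis.

We obtain a free rose with $r+3$ petals. Denote its homomorphism by
$$q:G_1\to F(x_1,\dots,x_r,y,z,u).$$
Choose a finite-index subgroup $G_2\lhd\Lambda$ inside $G_0\cap G_1$ that acts trivially on the set used in this move. Put $N=[\Lambda:G_2]$ and choose a prime $p>rN^2$.

For any group $H$ write $P_0H=H$ and $P_{j+1}H=[P_jH,P_jH](P_jH)^p$. The groups $K_j=P_jG_2$, for $j\ge2$, form a residual chain of $\Lambda$.

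*Step 2: moving the petals into $G_2$.* Let $y,z,x_i,u$ act on $(\mathbb Z/p)^2$ by the translations $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$ respectively. Let $\Theta$ be the union of the loops
$$w_{ik}=y^{kN}x_iz^{kN}u\qquad(1\le i\le r,\ 0\le k<N)$$
at the origin. These are exactly its first-return loops. They form a basis because the $y$-, $z$- and $u$-edges form a spanning tree. The move gives a free rose with petals $w_{ik}$.

Next let $\Theta$ be the wedge of the $r$ cycles $w_{i0}w_{i1}\cdots w_{i,N-1}$. Each letter $w_{ik}$ occurs on exactly one edge. So after numbering the vertices by distinct elements of $\mathbb Z/p$, we can extend the letters to translations of $\mathbb Z/p$. The move gives a rose $R^*=R(\delta_1,\dots,\delta_r)$.

The group $P_1G_2$ acts trivially in the first of these two moves, and $P_2G_2$ acts trivially in the second. By (3), $\mu_{K_j}(R)\ge c_0\,\mu_{K_j}(R^*)$ for a constant $c_0>0$ and all $j\ge2$.

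All $N$-th powers lie in $G_2$. Hence the label of $w_{ik}$ is independent of $k$ modulo $G_2$, and so $\delta_i\in G_2$. Let $\bar q:G_2\to F_r$ be $q$ followed by killing $y,z,u$. Then $\bar q(\delta_i)=x_i^N$.

*Step 3: independent phases.* The group $H=\langle\delta_1,\dots,\delta_r\rangle$ is free of rank $r$. Since $p\nmid N$, the Burnside basis theorem shows that $\bar q$ induces surjections, hence isomorphisms, $H/P_jH\to F_r/P_jF_r$ for all $j$.

As $\bar q(K_j)\subset P_jF_r$, it follows that $H\cap K_j=P_jH$. It also follows that the composite
$$(P_jH)^{\rm ab}\to K_j^{\rm f}\to(P_jF_r)^{\rm ab}$$
is an isomorphism modulo $p$. So the first map is injective.

Each component of $R^*_{K_j}$ is therefore a copy of the Cayley graph of $H/P_jH$, and its first homology injects into $K_j^{\rm f}$. Put $n=[H:P_jH]$. The polynomial of a component has the same Mahler measure as $\det(I-\mathsf Z)$, where $\mathsf Z$ is the $n\times n$ adjacency matrix with an independent variable on each edge. By (2), this measure is at least $m(\det\mathsf Z)$.

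The polynomial $\det\mathsf Z$ is linear in each row. Moreover $\|\det\mathsf Z\|^2$ is the permanent of the ordinary adjacency matrix, whose row and column sums are all $r$. By the van der Waerden inequality of Egorychev and Falikman [Eg], this permanent is at least $r^nn!/n^n\ge(r/e)^n$. Lemma 3.2 now gives
$$\mu_{K_j}(R^*)\ge\tfrac12\log(2^{20}/e)-8\log2>\tfrac12.\qquad∎$$

## 4. Isolating two closed orbits

Theorem 2.1 follows from Lemma 2.2, Proposition 3.1 (with $G_0$ the kernel of the action on $X$) and the next statement.

**Proposition 4.1.** *Under the hypotheses of Theorem 2.1, there are $X$, $\kappa$ and $x$ as in Lemma 2.2 for which $R$ is a free rose with two petals.*

### 4.1. Walls

Let $(W,S)$ be a right-angled Coxeter system. We use standard facts about its Cayley graph. Each wall is a set of edges with a common type in $S$, and it cuts $W$ into two convex half-spaces. The distance between two vertices is the number of walls separating them. Two walls *cross* if one has edges on both sides of the other. Crossing walls have distinct commuting types. Two distinct walls are *strongly separated* if they do not cross and no wall crosses both.

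Suppose $\mathfrak h,\mathfrak h'$ are strongly separated, the vertices $x,x_0$ are incident to $\mathfrak h$, and $y,y_0$ are incident to $\mathfrak h'$. A wall other than $\mathfrak h$ that separates $x$ from $x_0$ crosses $\mathfrak h$. It therefore cannot separate $y$ from $y_0$, so it separates $x$ from $y$ or $x_0$ from $y_0$. Thus
$$d(x,x_0)\le1+d(x,y)+d(x_0,y_0). \tag{4}$$

Assume now that $W$ is irreducible and infinite. Call an element *essential* if it is not conjugate into any $W_{S\setminus\{s\}}$.

**Lemma 4.2.** *Every essential element has a positive power $a$ that translates a geodesic line crossing a wall $\mathfrak h$, such that the walls $\mathfrak h_i=a^i\mathfrak h$ are pairwise strongly separated.*

*Proof.* Conjugate the element to one of minimal length, say $g$, and let $w$ be a reduced word for $g$. Every generator occurs in $w$. In $\cdots www\cdots$, consecutive occurrences of a letter $s$ are separated by a letter not commuting with $s$. This follows from minimality if $s$ occurs at least twice in $w$, and from irreducibility otherwise. So this word labels a geodesic line.

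Walls along the line whose types are equal or do not commute have nested forward half-spaces. The non-commutation graph of $S$ is connected, so any two walls at least $|S|$ periods apart are nested. Put $a=g^{2|S|+2}$, and let $\mathfrak h$ be a wall crossing the line. Then $\mathfrak h$ and $a\mathfrak h$ are separated by walls of every type. A wall crossing both would cross a wall of its own type, which is impossible. Pairwise strong separation follows by nesting. ∎

**Lemma 4.3.** *Suppose $a,b$ are as in Lemma 4.2, with walls $\mathfrak h_i$ and $\mathfrak h'_j$, and $\langle a\rangle\cap\langle b\rangle=1$. After replacing $a,b$ by positive powers, $F=\langle a,b\rangle$ is free on $a,b$, and its Cayley tree $T$ is dual to an $F$-invariant family of pairwise strongly separated walls. The walls dual to the line $\langle a\rangle$ are among the $\mathfrak h_i$.*

*Proof.* We claim that the line of $b$ crosses only finitely many $\mathfrak h_i$. Suppose it crosses $\mathfrak h_{i-1},\mathfrak h_i,\mathfrak h_{i+1}$ at vertices $x,y,z$. Let the line of $a$ cross them at $x_0,y_0,z_0$.

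A wall other than $\mathfrak h_i$ that separates $y$ from $y_0$ crosses $\mathfrak h_i$. So it separates neither $x$ from $x_0$ nor $z$ from $z_0$. It must then meet the segment $[x_0,z_0]$, since otherwise it would separate $y$ from both $x$ and $z$. Hence $d(y,y_0)$ is bounded independently of $i$.

If this happened for infinitely many $i$, then $a^{-i}b^{j(i)}$ would take finitely many values for suitable $j(i)$. This contradicts $\langle a\rangle\cap\langle b\rangle=1$, proving the claim.

So the line of $b$ lies between $\mathfrak h_{-n}$ and $\mathfrak h_n$ for some $n$. By strong separation, no $\mathfrak h'_j$ has an edge in either half-space beyond $\mathfrak h_{\pm(n+1)}$. For large $n'$ these two half-spaces are therefore disjoint from the half-spaces $B^\pm$ beyond $\mathfrak h'_{\pm n'}$.

Let $A^\pm$ be the half-spaces beyond $\mathfrak h_{\pm(n+2)}$. Then $A^\pm,B^\pm$ are pairwise disjoint and have pairwise strongly separated walls. Also $a^{2n+4}(W\setminus A^-)=A^+$ and $b^{2n'}(W\setminus B^-)=B^+$. The conclusion follows by ping-pong, using the translates of these four walls. ∎

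In this situation we have an $F$-equivariant map $\pi$ from $W$ to the vertex set $F$ of $T$. Along an edge of $W$, the value of $\pi$ changes exactly when that edge belongs to a wall of the family, and it then moves across the dual edge of $T$.

### 4.2. Passing to a Coxeter group

Consider homomorphisms $\rho:G\to W$ to finitely generated right-angled Coxeter groups that are injective on $\Gamma$. Choose one with $|S|$ minimal. By hypothesis 2, $W$ is irreducible. It is infinite by hypothesis 1. Each $W_{S\setminus\{s\}}$ is the image of a retraction $r_s$, so $\rho(\Gamma)$ is not conjugate into any of these subgroups. By [MO, Theorem 6.16], a subgroup with this property contains an essential element.

The set of essential elements is open in the profinite topology. Indeed, $g$ is essential exactly when it is conjugate to none of the $r_s(g)$. The maps $r_s$ are continuous, and $W$ is conjugacy separable [CM].

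The closed paths at the base vertex form a monoid whose labels generate $\Gamma$. This monoid surjects onto every finite quotient of $\Gamma$. Hence some closed path has essential image in $W$. Take a power of it whose image $a$ is as in Lemma 4.2.

Subdivide every edge $e$ of $\mathcal T$ into the same number $\ell$ of pieces. Assign to the pieces letters from $S\cup\{1\}$ whose product is $\rho(\lambda(e))$. Let $V$ be the new vertex set. Let $\widehat{\mathcal T}$ be the directed graph on $W\times V$ with an edge $(g,v)\to(gs,v')$ for each piece $v\to v'$ with letter $s$. The group $W$ acts on it on the left. We regard functions on $W$ as functions on $\widehat{\mathcal T}$.

Hypothesis 1, strong connectivity and injectivity of $\rho$ on $\Gamma$ give:

**(U)** *There is at most one path from any vertex of $\widehat{\mathcal T}$ to any other, and there are no nontrivial closed paths.*

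### 4.3. The fastest tracks

Let $\operatorname{ht}:W\to\mathbb Z$ record position among the walls $\mathfrak h_i$, so that $\operatorname{ht}(ag)=\operatorname{ht}(g)+1$. For a path $P$, let $|P|$ be its length and $\Delta(P)$ its change in height.

**Lemma 4.4.** *There are $\sigma,B>0$ and a nonempty finite set of bi-infinite paths in $\widehat{\mathcal T}$, called tracks, with the following properties. Each track is translated forward by $n\sigma$ edges by some $a^n$ with $n>0$. Moreover, writing $\operatorname{ex}(P)=|P|-\sigma\Delta(P)$:*

* **(T1)** *$\operatorname{ex}(P)\ge-B$ for every path $P$.*
* **(T2)** *If a path goes from a track $L$ to a track $L'$, then $L=L'$ and the path runs along $L$.*
* **(T3)** *For every $E$ there is $k$ such that any path with $\operatorname{ex}(P)\le E$ and $|P|>2k$ runs along one track, apart from its first and last $k$ edges.*

*Proof.* Work in the locally finite graph $Q=\langle a\rangle\backslash\widehat{\mathcal T}$, on whose paths $\Delta$ is defined. It has a closed path with $\Delta=1$, of length $\sigma_0$ say.

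Let $Q_0$ be the set of initial vertices of paths with length at most $4\sigma_0$ and $\Delta\ge2$. By (4), $Q_0$ is finite. A path visiting $Q_0$ at most $j$ times satisfies
$$\Delta(P)\le |P|/(4\sigma_0)+2j+1.$$
By iteration, a closed path missing $Q_0$ has $\Delta(P)\le|P|/(4\sigma_0)$. So all but finitely many simple cycles have $\Delta(P)\le|P|/(2\sigma_0)$.

Consequently $\Delta(P)/|P|$ attains a maximum $1/\sigma\ge1/\sigma_0$ over simple cycles, and it does so on finitely many of them. Define the tracks to be the lifts of these cycles. There are finitely many, since each cycle has $\Delta>0$.

There are $\delta,B>0$ such that every other simple cycle has $\operatorname{ex}\ge\delta|P|$, and every simple path has $\operatorname{ex}\ge\delta|P|-B$. Any path in $Q$ decomposes into simple cycles and a simple path. This proves (T1). It also shows that a path meeting no track has $\operatorname{ex}(P)\ge\delta|P|-B$.

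For (T2), let $P$ go from $x\in L$ to $y\in L'$, and let $a^n$ preserve both tracks. We can travel from $x$ to $a^{nj}y$ by following $P$ and then $L'$. We can also follow $L$ and then $a^{nj}P$. By (U) these paths coincide. For large $j$ this makes $L$ and $L'$ share a whole period, so $L=L'$. Then (U) forces $P$ to run along $L$.

Finally, if $\operatorname{ex}(P)\le E$, then every subpath has $\operatorname{ex}\le E+2B$. So every sufficiently long subpath meets a track, and (T3) follows from (T2). ∎

We now normalize. Translate the whole picture by an element of $W$, thereby conjugating $a$, so that a track $L_*$ passes through $(1,v)$ for a vertex $v$ of $\mathcal T$. Replace $a$ by a power that preserves every track. Then $a$ is the image of a closed path $\alpha$ at $v$.

The closed paths at $v$ form a noncommutative free monoid. Choose one, $\gamma$, that does not commute with $\alpha$. For suitable $j>0$, the path $\beta=\alpha\gamma^j$ has essential image $b$, by profinite openness. The paths $\alpha$ and $\beta$ do not commute, so they have no common positive power. By (U), $\langle a\rangle\cap\langle b\rangle=1$.

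Replace $a,b$ by powers as in Lemmas 4.2 and 4.3, obtaining $\pi:W\to T$. Redefine $\operatorname{ht}(g)$ as the exponent of the vertex of $\langle a\rangle$ nearest to $\pi(g)$. This rescales the old height up to bounded error. So Lemma 4.4 still holds with the same tracks and new constants. Now $a$ translates every track by exactly $\sigma$ edges. On each track $L$ choose a vertex $x_L$ with $\pi(x_L)=1$.

### 4.4. Choosing the two orbits

Form a finite directed graph $\mathcal D$ whose vertices are the tracks. Draw an arrow $L\to L'$ if $\widehat{\mathcal T}$ contains a path from $L$ to $bL'$. For all large $J$ there is then a unique path from $a^{-J}x_L$ to $ba^Jx_{L'}$. Its length is $2J\sigma+d(L,L')$, where $d(L,L')$ does not depend on $J$.

Because $b$ is the image of a closed path at $v$, there is an arrow $L_*\to L_*$. Let $\omega$ be the minimum mean value of $d$ over closed walks in $\mathcal D$. Choose a closed walk attaining it, of length $n\ge2$, based at a track $L_0$. The sum of $d-\omega$ is nonnegative on closed walks. It is therefore bounded below on all walks, say by $-B'$ with $B'\ge 0$.

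Fix an integer $E>2B+B'+2|\omega|$. Choose $J$ so large that $2J\sigma\ge E$, the paths just described exist for all arrows, and the following holds.

**(∗)** *Let $P$ be a path in $\widehat{\mathcal T}$ that starts where $\pi=1$, ends at height $2J$, and has $|P|\le2J\sigma+E$. Then $P$ passes through $a^Jx_L$ for some track $L$. Also, every vertex of $\pi(P)$ has distance less than $J$ from the segment $[1,a^{2J}]$.*

This is possible by (T3), since there are finitely many tracks and they are $a$-periodic.

Define a homomorphism $\chi:F\to\mathbb Q$ by $\chi(a)=\sigma$ and $\chi(b)=\omega$. Put
$$w_1=a^{4J},\qquad w_2=(a^Jba^J)^n,\qquad H=\langle w_1,w_2\rangle,\qquad x_0=x_{L_0}.$$
The track $L_0$ gives a path $\hat\gamma_1$ from $x_0$ to $w_1x_0$. The chosen closed walk gives a path $\hat\gamma_2$ from $x_0$ to $w_2x_0$. Their lengths are $|\hat\gamma_i|=\chi(w_i)$.

Let $T_H\subset T$ be the minimal $H$-invariant subtree. The quotient $H\backslash T_H$ is a theta graph. One arc is labelled $a^{2J}$ and has the base point at its midpoint. The two returning arcs are labelled $a^{2J}$ and $b(a^{2J}b)^{n-1}$. This graph is folded, so $H$ is free on $w_1,w_2$.

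Call the lifts to $T_H$ of these segments $a^{2J}$ *buffers*. Let $\pi_H:W\to T_H$ be $\pi$ followed by nearest-point projection.

### 4.5. The finite cover

**Lemma 4.5.** *For every $D$ there is an $H$-invariant convex set $Y\subset W$ containing the $D$-neighbourhood of $H$, with $H\backslash Y$ finite.*

*Proof.* Enlarge $D$ so that the neighbourhood $\mathcal N$ is connected. Let $Y$ be the intersection of the half-spaces containing $\mathcal N$. Each fibre of $\pi_H$ is convex and meets $\mathcal N$ in a nonempty set of bounded size.

Given $y\in Y$, choose $x\in\mathcal N$ in the same fibre. A wall separating $x$ from $y$ has an edge in this fibre. By the definition of $Y$, it also has an edge in $\mathcal N$. It crosses at most one wall dual to $T_H$, so the latter edge lies in the same fibre or an adjacent one. There are boundedly many such edges. Hence $d(x,y)$ is bounded. ∎

For $y\in Y$ and $s\in S$, put $y*s=ys$ if $ys\in Y$, and $y*s=y$ otherwise. This defines a right action of $W$ on $Y$. Indeed, each $s$ acts as an involution. If $s$ and $s'$ commute, then $Y$ meets the square $y\langle s,s'\rangle$ in a vertex, an edge or the whole square, and in each case their actions commute.

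This action commutes with the left action of $H$. So $X=H\backslash Y$ is a finite right $G$-set via $\rho$, and
$$\kappa(Hy,g)=\ell\varphi(g)-\chi\bigl(\pi_H(y*\rho(g))\bigr)+\chi\bigl(\pi_H(y)\bigr)$$
is a well-defined cocycle.

Define $\widehat{\mathcal T}_Y$ on $Y\times V$ in the same way as $\widehat{\mathcal T}$, using $*$ in place of multiplication. Then $H\backslash\widehat{\mathcal T}_Y$ is a subdivision of $\mathcal T\times X$. The cost of a path is its length minus the change of $\chi\circ\pi_H$ along a lift. We use this formula for all paths in $\widehat{\mathcal T}_Y$. Call such a path *genuine* if it is also a path in $\widehat{\mathcal T}$.

By (4), a path of length at most $2J\sigma+E$ that crosses the walls of two adjacent edges of $T_H$ stays within bounded distance of $H$. The bound does not depend on $Y$. Choose $D$ so large that all such paths are genuine, and that $\hat\gamma_1,\hat\gamma_2$ lie in $\widehat{\mathcal T}_Y$. Their images $\gamma_1,\gamma_2$ are zero-cost closed paths at $x=Hx_0$.

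### 4.6. Proof of Proposition 4.1

*Closed paths have nonnegative cost.* Let $\gamma$ be a nontrivial closed path in $H\backslash\widehat{\mathcal T}_Y$. Lift its repetitions to a bi-infinite path $\tilde\gamma$, translated through one period by $g\in H$. The cost of $\gamma$ is $|\gamma|-\chi(g)$. This is positive if $g=1$, so assume $g\ne1$.

The oriented axis of $g$ in $T_H$ is a succession of buffers, each followed by at most one $b$-edge. The walk $\pi_H(\tilde\gamma)$ visits each vertex of the axis finitely often, and its first visits occur in order. At each first visit it has just crossed a wall of $T_H$, so $\pi=\pi_H$ there.

Cut $\tilde\gamma$ at its first visits to the initial vertices of the buffers. This gives one piece $P_I$ for each buffer $I$ on the axis. Call $I$ *good* if the axis traverses it in the positive $a$-direction and $|P_I|\le2J\sigma+E$. Otherwise call it *bad*.

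A bad piece has cost at least $E-|\omega|$. For a negatively traversed buffer this uses $2J\sigma\ge E$.

A good piece is genuine. If $I$ starts at $u\in F$, then (∗) applied to $u^{-1}P_I$ shows that $P_I$ passes through $ua^Jx_L$ for some track $L$. Call this vertex its *mark*.

Consider consecutive good buffers, with tracks $L$ and $L'$. There are two cases.

* If the buffers are adjacent, then $L=L'$ by (T2), and the cost between the marks is $0$.
* Otherwise a $b$-edge separates them. It is traversed positively, because it adjoins a buffer in its own arc of the theta graph (as $n\ge2$). So $L\to L'$ is an arrow of $\mathcal D$. By (U), the cost between the marks is $d(L,L')-\omega$.

If all buffers are good, the cost of $\gamma$ is the sum of $d-\omega$ over a closed walk in $\mathcal D$, possibly trivial. It is therefore nonnegative.

If some buffer is bad, consider a maximal run of good pieces. By (T1), the part before its first mark costs at least $-B$, and the part after its last mark costs at least $-B-|\omega|$. The part between costs at least $-B'$. Each run is followed by a bad piece. By the choice of $E$, the total cost of $\gamma$ is strictly positive.

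*Zero-cost closed paths at $x$.* Let $\gamma$ be a nontrivial one, lifted to start at $x_0$. All buffers are good, so $\tilde\gamma$ is genuine and every edge of the axis is traversed positively. Since $\pi(x_0)=1$, (∗) shows that $1$ has distance less than $J$ from some buffer on the axis. As $1$ is itself the midpoint of a buffer, it lies on the axis.

Thus $g$ is a positive word in $w_1,w_2$. By (U), the path from $x_0$ to $gx_0$ is the corresponding concatenation of translates of $\hat\gamma_1$ and $\hat\gamma_2$. So $\gamma$ is a concatenation of $\gamma_1$ and $\gamma_2$. Neither $\gamma_i$ visits $x$ in its interior, since $w_i$ is not a product of two nonempty positive words in $w_1,w_2$.

*The rose is free.* Let $y\in Y$ be the $W$-coordinate of $x_0$. If $x_0$ is a subdivision vertex, use instead the terminal vertex of the original edge containing it. Let $G'$ be the stabilizer of $Hy\in X$. The equation $y*\rho(g)=q(g)y$ defines a homomorphism $q:G'\to H$. It takes the label of $\gamma_i$ to $w_i$. ∎

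This completes the proof of Theorem 2.1.

## 5. From Mahler measure to torsion

### 5.1. Transition graphs

Let $\Lambda$ be a group as in Theorem A or B. We choose a finite-index subgroup $G=\Pi\rtimes\langle t\rangle$ that embeds in a right-angled Artin group. Here $\Pi=\pi_1Z$ for a compact surface or graph $Z$. The automorphism $g\mapsto t^{-1}gt$ is induced by a map $\phi:Z\to Z$ preserving a graph $\tau\subset Z$. On $\tau$ it sends vertices to vertices and edges to edge paths. The choices are as follows.

**3-manifolds.** If $\operatorname{vol}(M)>0$, then $M$ virtually fibers and $\pi_1M$ virtually embeds in a right-angled Artin group [Ag, Wi, PW]. Take $Z$ to be the fibre of such a cover. After passing to a power, the monodromy is pseudo-Anosov on an invariant $\pi_1$-injective subsurface, whose mapping torus is hyperbolic.

In this subsurface take an invariant train track $\tau$ [BH2]. After an isotopy, the monodromy carries a regular neighbourhood of $\tau$ into itself. Collapsing the neighbourhood gives $\phi$. It sends train paths to train paths, and its transition matrix has spectral radius greater than $1$.

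Train paths lift to embedded paths in the universal cover $\widetilde Z$. Otherwise one would bound a disc of positive index made of complementary regions of nonpositive index.

**Hyperbolic free-by-cyclic groups.** These virtually embed in right-angled Artin groups [HW, Ag], and their monodromy grows exponentially. Take a relative train track map $\phi$ on a graph $Z=\tau$, and fix an exponentially growing stratum. When an iterate of an edge of this stratum is tightened, no edge of the stratum cancels [BH1, §5]. So a lift of that iterate to the tree $\widetilde Z$ crosses each lifted edge of the stratum at most once.

In both cases choose a lift $\tilde\phi$ with $\tilde\phi(gz)=(t^{-1}gt)\tilde\phi(z)$, and choose oriented lifts $\tilde e$ of the edges of $\tau$. In the surface case, make these choices within one invariant lift of the subsurface.

Define a $G$-graph $\mathcal T^{\rm all}$ whose vertices are the edges of $\tau$. Each occurrence of $g\tilde e'$ in $\tilde\phi(\tilde e)$ gives an arrow $e\to e'$ with label $tg$. Its sign records the direction of traversal. Let $\varphi:G\to\mathbb Z$ be the projection with $\varphi(t)=1$.

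Paths from $e$ to $e'$ with label $t^kg$ correspond bijectively to occurrences of $g\tilde e'$ in $\tilde\phi^k(\tilde e)$. Let $\mathcal T$ be a strongly connected component of spectral radius greater than $1$, namely the chosen stratum in the free-by-cyclic case. The embedding statements above give hypothesis 1 of Theorem 2.1.

The group $\Gamma$ is then a nonabelian subgroup of a torsion-free Kleinian group or of a torsion-free hyperbolic group. In such groups, centralizers of nontrivial elements and normalizers of nontrivial abelian subgroups are abelian. So $\Gamma$ has no two commuting nontrivial normal subgroups, and hypothesis 2 holds.

Theorem 2.1 gives a residual chain $(K_j)$ of $\Lambda$ with
$$\mu_{K_j}(\mathcal T^{\rm all})\ge c>0. \tag{5}$$

### 5.2. Abelian covers

Fix a finite-index subgroup $K\lhd G$, and put $K[n]=\ker(K\to K^{\rm f}/nK^{\rm f})$. The relation between Mahler measure and torsion in abelian covers is classical; see [Le1]. We need it for these particular characteristic subgroups, so we give a proof.

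**Proposition 5.1.** *As $n\to\infty$ through the factorials,*
$$\liminf\frac{\log|\operatorname{Tor}H_1(K[n])|}{[G:K[n]]}\ge\mu_K(\mathcal T^{\rm all}).$$

*Proof.* Write $K=(K\cap\Pi)\rtimes\langle s\rangle$, where $s=t^dg_0$ with $d>0$ and $g_0\in\Pi$. Then $K^{\rm f}=A\oplus\langle s\rangle$, where $A$ is the image of $K\cap\Pi$. Let $r$ be the rank of $A$, so that $[K:K[n]]=n^{r+1}$.

Let $Z_n$ be the cover of $Z$ with group $K[n]\cap\Pi$, and let $\tau_n$ be the preimage of $\tau$. The map $g_0^{-1}\tilde\phi^d$ induces a map $\Psi$ of $Z_n$ commuting with $A/nA$. With $V=H_1(Z_n;\mathbb Z)$ we have
$$H_1(K[n])\cong\mathbb Z\oplus V/(\Psi^n-1)V. \tag{6}$$
For a linear map, write $\operatorname{ent}=\sum\log\max(1,|\theta|)$, summed over its eigenvalues $\theta$.

*Step 1: eigenvalues.* For a unitary character $\xi$ of $A$, let $\Psi(\xi)$ be the action on the $\xi$-twisted 1-chains of $\tau_1$. The graph $\mathcal T^{\rm all}_K$ is graded by $\mathbb Z/d$, and its vertices of degree zero are the edges of $\tau_1$. Passing to first returns to these vertices gives $p_K(s,\xi)=\det(I-s\Psi(\xi))$.

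By Jensen's formula, $m(p_K)$ is the mean of the continuous function $\xi\mapsto\operatorname{ent}\Psi(\xi)$. Taking Riemann sums gives
$$\operatorname{ent}\bigl(\Psi|C_1(\tau_n)\bigr)=n^r\bigl(m(p_K)+o(1)\bigr).$$

The quotient $C_1(\tau_n)/H_1(\tau_n)$ embeds in $C_0(\tau_n)$, where all eigenvalues have modulus at most $1$.

In the surface case, the kernel of $H_1(\tau_n)\to V$ is a quotient of $H_2(Z_n,\tau_n)$. This group has a basis of complementary regions of the neighbourhood of $\tau_n$. Each such region lies in the image of at most one region under the monodromy homeomorphism. So the eigenvalues here also have modulus at most $1$. In both cases,
$$\operatorname{ent}(\Psi|V)\ge n^r\bigl(m(p_K)+o(1)\bigr). \tag{7}$$

*Step 2: separating the roots of unity.* Each $A/nA$-isotypic component of $V\otimes\mathbb C$ is a homology group of $Z_1$ twisted by a unitary character. A fixed cellular model therefore gives constants $k,C\ge1$, independent of $n$, such that these components have dimension at most $k$ and all eigenvalues have modulus at most $C$.

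Let $V_0$ and $V_1$ be the intersections of $V$ with the sums of the generalized eigenspaces with $\theta^n=1$ and $\theta^n\ne1$, respectively. We claim that
$$\log[V:V_0\oplus V_1]=O(n^r\log n). \tag{8}$$

For each Galois orbit of characters $\xi$ of $A/nA$, let $V_\xi$ be the intersection of $V$ with the rational isotypic component. Then $n^rV\subset\bigoplus V_\xi$, and $V_\xi$ has rank at most $k$ over the cyclotomic ring $\mathbb Z[\xi]$.

Factor the characteristic polynomial of $\Psi$ on $V_\xi$ over $\mathbb Z[\xi]$ according to whether $\theta^n=1$. The resultant $\varrho$ of the two factors is nonzero and satisfies $\varrho V_\xi\subset V_0\oplus V_1$. All conjugates of $\varrho$ have modulus at most $(C+1)^{k^2}$. Since $\operatorname{rank}V\le kn^r$, this proves (8).

Put $U=\Psi^n-1$. The finite group $V_1/(V_1\cap UV)$ embeds in $V/UV$. Also
$$[V_1\cap UV:UV_1]\le[UV:U(V_0\oplus V_1)]\le[V:V_0\oplus V_1].$$
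Hence
$$\log|\operatorname{Tor}(V/UV)|\ge\sum_{\theta^n\ne1}\log|\theta^n-1|-O(n^r\log n). \tag{9}$$

*Step 3: a Liouville estimate.* Let $\operatorname{tot}(n)$ be Euler's totient. Suppose $\theta^n\ne1$ and $\zeta^n=1$. Then $\theta-\zeta$ is a nonzero algebraic integer of degree at most $k\operatorname{tot}(n)$, and all its conjugates have modulus at most $C+1$. So
$$|\theta-\zeta|\ge(C+1)^{-k\operatorname{tot}(n)}.$$

If $|\theta^n-1|<\frac12$, then some such $\zeta$ satisfies $|\theta-\zeta|\le2|\theta^n-1|$. Otherwise $|\theta^n-1|\ge\frac13\max(1,|\theta|)^n$. In both cases
$$\log|\theta^n-1|\ge n\log\max(1,|\theta|)-O(\operatorname{tot}(n)).$$

Combining this with (6), (7) and (9) gives
$$\frac{\log|\operatorname{Tor}H_1(K[n])|}{n^{r+1}}\ge m(p_K)-o(1)-O\!\left(\frac{\log n+\operatorname{tot}(n)}{n}\right).$$
Along the factorials, $\operatorname{tot}(n)/n=\prod_{p\mid n}(1-1/p)\to0$. ∎

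### 5.3. Proofs of the theorems

*Torsion growth in Theorems A and B.* By (5) and Proposition 5.1, choose increasing factorials $n_j$ so that $\Lambda_j=K_j[n_j]$ satisfies
$$\log|\operatorname{Tor}H_1(\Lambda_j)|\ge\frac c2[G:\Lambda_j]=\frac{c}{2[\Lambda:G]}\,[\Lambda:\Lambda_j].$$
Each $\Lambda_j$ is characteristic in $K_j$, hence normal in $\Lambda$. The groups are nested because $K_{j+1}\le K_j$ and $n_j\mid n_{j+1}$. Their intersection is trivial. ∎

*The $L^2$-torsion in Theorem B.* Since $L^2$-torsion is multiplicative in finite covers, we may work with the subgroup $G$ of §5.1. Let $\mathsf A$ be the signed adjacency matrix of $\mathcal T^{\rm all}$ over $\mathbb ZG$. The mapping torus formula [Lü, §7.4; Cl] says that $I-\mathsf A$ is injective on $\ell^2$ and that
$$-\rho^{(2)}(G)=\log\det\nolimits_G(I-\mathsf A),$$
where $\det_G$ is the Fuglede–Kadison determinant.

Put $K_j'=\ker(K_j\to K_j^{\rm f})$. Restricting to the finite-index abelian subgroup $K_j^{\rm f}$ shows that $\mu_{K_j}(\mathcal T^{\rm all})$ is the logarithm of the determinant of $I-\mathsf A$ over $G/K_j'$.

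The groups $K_j'$ are nested with trivial intersection, so the spectral measures of $|I-\mathsf A|$ converge weakly to the one over $G$. They have uniformly bounded support and no atom at zero. Upper semicontinuity of the logarithmic integral, together with (5), gives $-\rho^{(2)}(G)\ge c$. ∎

*Theorem C.* Apply the construction to $\Lambda=\pi_1\Sigma\rtimes\mathbb Z$, giving $G$ the induced fibration. Take $n_j$ large enough that the right side of (7) is at least $\frac12n_j^r\,m(p_{K_j})$. Let $\Sigma_j$ have group $\Lambda_j\cap\pi_1\Sigma$. This group is normal in $\Lambda$, so the original monodromy has a lift $\phi_j$.

Let $d_j\mathbb Z$ be the image of $K_j$ in $\Lambda/\pi_1\Sigma=\mathbb Z$. Then $\deg(\Sigma_j\to\Sigma)=n_j^r[\Lambda:K_j]/d_j$. The group $\Lambda/\pi_1\Sigma_j$ is finite-by-cyclic, so $\phi_j^{d_j}$ and $\Psi$ agree on homology after both are raised to a suitable common power. By (5) and (7),
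$$\operatorname{ent}\bigl(\phi_j|H_1(\Sigma_j)\bigr)\ge\frac{c}{2[\Lambda:G]}\deg(\Sigma_j\to\Sigma).$$

A fixed cellular model for the original monodromy shows that the eigenvalues of the $\phi_j$ are uniformly bounded, and that their number is $O(\deg)$. The theorem follows. ∎
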